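\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=30mm]{geometry}

\newcommand\ten{\otimes}
\newcommand\hten{\mathbin{\hat{\otimes}}}
\newcommand\Lten{\otimes^{\mathbf{L}}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\g{\mathfrak{g}}
\newcommand\p{\mathfrak{p}}
\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cD{\mathcal{D}}
\newcommand\cK{\mathcal{K}}
\newcommand\cT{\mathcal{T}}
\newcommand\sF{\mathscr{F}}
\newcommand\sK{\mathscr{K}}
\newcommand\sM{\mathscr{M}}
\newcommand\sO{\mathscr{O}}
\newcommand\sX{\mathscr{X}}
\newcommand\sY{\mathscr{Y}}
\renewcommand\H{\mathrm{H}}
\newcommand\HH{\mathrm{HH}}
\newcommand\HC{\mathrm{HC}}
\newcommand\HN{\mathrm{HN}}
\newcommand\HP{\mathrm{HP}}
\newcommand\KU{\mathrm{KU}}
\newcommand\Kinf{K^{\mathrm{inf}}}
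\newcommand\Ktop{K^{\mathrm{top}}}
\newcommand\KDel{K^{\mathrm{Del}}}
\newcommand\cts{\mathrm{cts}}
\newcommand\Nuc{\mathrm{Nuc}}
\newcommand\Res{\mathrm{Res}}
\newcommand\fib{\mathrm{fib}}
\newcommand\ch{\mathrm{ch}}
\newcommand\ev{\mathrm{ev}}
\newcommand\tr{\mathrm{tr}}
\newcommand\Sum{\mathrm{sum}}
\newcommand\RG{\mathbf{R}\Gamma}
\newcommand\co{\colon\thinspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}

\begin{document}
\title{Deligne cohomology as algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $K$-theory of nuclear gaseous modules on a complex manifold is its Deligne $K$-theory, integrally and in every degree. This is Clausen's modified Hodge conjecture. For a smooth proper complex variety $X$, it says that Deligne $K$-theory is the algebraic $K$-theory of $X$ with coefficients in one discrete ring, that of infinite matrices with quasi-exponentially decaying entries.
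\end{abstract}

\maketitle

\section*{Introduction}

In \cite{P1,P2}, Pridham extracted Deligne cohomology from algebraic $K$-theory by analytic means. For a complex variety $X$, he showed that smooth functions on the presheaf $B\mapsto K(X\ten_{\Cx}B)$ are dual to the fibre of the Chern character from Blanc's semi-topological $K$-theory \cite{Blanc} to cyclic homology. That description has real coefficients, and it agrees with Deligne cohomology only up to Bott torsion. It leaves open whether Deligne cohomology itself, with its lattices and intermediate Jacobians, is the $K$-theory of a category attached to $X$.

A candidate was proposed by Clausen \cite{Clausen}, on the basis of joint work with Scholze. A complex manifold $M$ has a dualisable category $\Nuc(M)$ of nuclear gaseous $\sO_M$-modules, to which Efimov's continuous $K$-theory \cite{Ef1} applies. It also has a sheaf of spectra
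\[
 \KDel_M:=\fib\Bigl(\KU\xrightarrow{\ch}\prod_{p>0}(\sO_M\to\ldots\to\Omega_M^{p-1})[2p]\Bigr),
\]
the $K$-theoretic form of integral Deligne cohomology (cf.\ \cite{Kar,HQ}). The \emph{modified Hodge conjecture} asserts that the two theories agree; see also \cite[\S 3]{Jin}. Clausen and Scholze describe nuclear gaseous vector spaces as modules over a non-unital ring of operators, and we work with that description throughout (Remark \ref{gasrmk}). Up to Morita equivalence, the ring is
\[
 \cG:=\{(a_{ij})_{i,j\ge0}\,:\,|a_{ij}|\le Ce^{-(i+j)^{\epsilon}}\text{ for some }C,\epsilon>0\}.
\]

Our main result, Corollary \ref{maincor}, proves the conjecture. For every complex manifold $M$, it gives a natural equivalence
\[
 K^{\cts}(\Nuc(M))\simeq\RG_c(M,\KDel_M).
\]
For a smooth proper variety $X$, Corollary \ref{gagacor} turns this into a statement about ordinary algebraic $K$-theory:
\[
 K(X\ten_{\Cx}\cG)\simeq\RG(X(\Cx),\KDel).
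\]
Thus Deligne $K$-theory is the value of the functor studied in \cite{P2} on a single non-commutative ring, with no completion, sheafification or Bott inversion. In particular, every Hodge class in $\KU^0(X(\Cx))$ comes from $K_0(X\ten\cG)$ (Corollary \ref{hodgecor}).

The closest earlier results are those of Wodzicki \cite{Wod} and Corti\~nas--Thom \cite{CT}. For algebras stabilised by a sufficiently large operator ideal, they identify the difference between algebraic and topological $K$-theory with \emph{algebraic} cyclic homology over $\Q$. From \cite{CT} we take the strategy of proving that infinitesimal $K$-theory is homotopy invariant. The invariance theorems used there and in \cite{AC} descend from \cite{Hig,CuT}, and need ideals containing operators with polynomially decaying singular values, so they do not apply to $\cG$. The non-archimedean counterparts of our results are due to Efimov \cite{Ef2} and C\'ordova Fedeli \cite{Cordova}.

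The proof has two parts. In \S\ref{HCsn} we show that after stabilisation by $\cG$, algebraic cyclic homology becomes continuous cyclic homology. This is the expected answer and may be known to Clausen and Scholze, but we know of no written proof. The telescoping arguments there are modelled on their calculations with solid abelian groups.

The heart of the paper is \S\ref{htpysn}, where we prove homotopy invariance by induction on the degree. We use a residue against the unit $\exp(1/t)$ to define the derivative at $t=0$ of a $K$-theory class on a disc. This is an analytic version of an operator from the Witt vector action on $NK$-groups \cite{Wei}. A geometric series shows that the derivative kills classes restricted from the ideal $(t_1t_2)$ on a bidisc. Dimension shifting, in the spirit of \cite{Gab}, then shows that it kills infinitesimal $K$-theory, and a Cauchy formula shows that all families of classes are constant.

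In \S\ref{Delsn} we combine the two parts and pass from algebras to manifolds and varieties.

\tableofcontents

\section{Quasi-exponential matrices}

\subsection{Admissible spaces}

\begin{definition}
Let $\N=\{0,1,\ldots\}$, and for $i\in\N^d$ write $|i|$ for the sum of the coordinates. A family of numbers indexed by $\N^d$ is \emph{quasi-exponential} (q.e.) if it is $O(\exp(-|i|^{\epsilon}))$ for some $\epsilon>0$. Let $\cI$ be the category of the sets $\N^d$, $d\ge0$, and polynomially bounded maps.
\end{definition}

The category $\cI$ has finite products and a terminal object $\N^0$, and all its other objects are isomorphic to $\N$.

By a \emph{space} we mean an ind-object $V=\{V_\alpha\}$ in complex Banach spaces, and $\hten$ denotes the levelwise completed projective tensor product. In algebraic constructions, a space stands for its underlying vector space $\varinjlim V_\alpha$.

\begin{definition}
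For $I\in\cI$, let $\g_I$ and $\p_I$ be the spaces of q.e.\ and of polynomially bounded functions on $I$, regarded as ind-systems of weighted $\ell^1$-spaces. Set $\g:=\g_{\N}$ with pointwise multiplication, and $\cG:=\g_{\N^2}$ with matrix multiplication. Write $\g_I(V)$ and $\cG(V)$ for the vector spaces underlying $\g_I\hten V$ and $\cG\hten V$.
\end{definition}

Thus an element of $\g_I(V)$ is represented by a family in some $V_\alpha$ with q.e.\ norms. We have $\g_{I\times J}=\g_I\hten\g_J$. A morphism $\phi\co I\to J$ in $\cI$ induces $\phi_*\co\g_I\to\g_J$ by summing over fibres, and $\phi^*\co\p_J\to\p_I$ by composition.

\begin{definition}
A space $V$ is \emph{admissible} if for every $\alpha$, some transition map $V_\alpha\to V_\beta$ has the form $v\mapsto\sum_{j\in\N}f_j(v)y_j$, for functionals $f_j$ and vectors $y_j$ whose norms are q.e.
\end{definition}

The spaces $\g_I$ are admissible, and admissibility passes to finite sums, retracts and tensor products.

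Fix $k:=\Q(\sqrt{-1})$. Unadorned algebraic tensor products and algebraic Hochschild complexes in \S\S1--3 are over $k$. Since $k$ is \'etale over $\Q$, the resulting cyclic homology theories agree with those over $\Q$. For a non-unital $k$-algebra $R$, put $R^+:=k\oplus R$.

\begin{lemma}\label{flatlemma}
For $V$ admissible, the left $\cG^+$-module $\g(V)$ of column vectors is flat, and $\cG\cdot\g(V)=\g(V)$. For every space $W$, multiplying rows by columns gives an isomorphism $\g(W)\ten_{\cG^+}\g(V)\cong W\hten V$. The same holds with left and right interchanged.
\end{lemma}
\begin{proof}
Given finitely many $x_l\in\g(V_\alpha)$, choose $f_j,y_j$ as in the definition. Set $y=(y_j)\in\g(V)$ and $h_l=(f_j(x_{l,i}))_{i,j}\in\cG$, so that $x_l=h_ly$. If $\sum r_lx_l=0$ with $r_l\in\cG^+$, we may assume that this holds at level $\alpha$, and applying the $f_j$ gives $\sum r_lh_l=0$. This is the equational criterion for flatness.

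An element $\xi\in W_\gamma\hten V_\alpha$ is the image of $((1\ten f_j)\xi)_j\ten y$, which gives surjectivity. If $\sum w_l\ten x_l$ maps to $0$, we may assume that its image $\xi$ vanishes in $W_\gamma\hten V_\alpha$. Then $\sum w_l\ten x_l=(\sum w_lh_l)\ten y$, and $\sum w_lh_l=((1\ten f_j)\xi)_j=0$.
\end{proof}

Applying this to $\g\hten V$ and $\g\hten W$ gives
\begin{equation}\label{tensoreq}
 \cG(W)\Lten_{\cG^+}\cG(V)\simeq\cG(W\hten V),\qquad k\Lten_{\cG^+}\cG(V)\simeq0\simeq\cG(V)\Lten_{\cG^+}k.
\end{equation}

\subsection{Admissible algebras}

\begin{definition}
An \emph{admissible algebra} is an ind-object in (not necessarily unital) Banach algebras whose underlying space is admissible. An element is \emph{small} if it has a representative of norm $<1$. An \emph{extension} is a levelwise exact sequence which is split as a sequence of spaces.
\end{definition}

\begin{examples}\label{algex}
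The following are admissible, as are $\g$ and $\cG$.
\begin{enumerate}
\item The algebras $\Cx\langle t\rangle=\{\ell^1(\N,r^n)\}_{r>1}$ and $\Cx\langle t^{\pm1}\rangle=\{\ell^1(\Z,r^{|n|})\}_{r>1}$ of holomorphic germs along the closed unit disc and the unit circle. We write $A\langle t\rangle:=A\hten\Cx\langle t\rangle$, and similarly for circles and for several variables.

\item The Toeplitz algebra $\cT$ of series $\sum a_{ij}v^iv^{*j}$, where $v^*v=1$ and $\sum|a_{ij}|r^{i+j}<\infty$ for some $r>1$. Sending $v$ to $w$ gives an extension
\[
 0\to\cK\to\cT\to\Cx\langle w^{\pm1}\rangle\to0.
\]
Letting $v$ act as the unilateral shift represents $\cK$ by exponentially decaying matrices. This gives a morphism $\cK\to\cG$ sending $e:=1-vv^*$ to the matrix unit $e_{00}$.

\item The algebra $\sO(Z)=\{H^\infty(U)\}_{U\supset Z}$ of holomorphic germs along a compact subset $Z$ of a complex $d$-manifold. Indeed, for $U'\Subset U$, cover $U'$ by finitely many polydiscs whose doubles are relatively compact in $U$. The functions vanishing to order $N$ at their centres have codimension $O(N^d)$, and restrict to $U'$ with norm $O(2^{-N})$. So restriction between the Hilbert spaces of square-integrable holomorphic functions has q.e.\ singular values, and these Hilbert spaces define the same ind-object.
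\end{enumerate}
\end{examples}

\begin{definition}
A functor $E$ from admissible algebras to abelian groups is \emph{homotopy invariant} if the evaluations $\ev_0,\ev_1\co A\langle t\rangle\to A$ induce the same map for all $A$. A spectrum-valued functor is homotopy invariant if its homotopy groups are.
\end{definition}

By the substitution $t\mapsto st$, this is equivalent to $E(A)\to E(A\langle t\rangle)$ being an isomorphism for all $A$.

\subsection{Infinitesimal $K$-theory}

We write $K$ for non-connective algebraic $K$-theory, and $\Kinf$ for the fibre of the Goodwillie--Jones Chern character $K\to\HN$ to negative cyclic homology. Invariants $E$ are extended to non-unital algebras by $E(R):=\fib(E(R^+)\to E(k))$. We use the following standard facts.
\begin{itemize}
\item There is a fibre sequence $\HC[1]\to\HN\to\HP$. The theories $K$ and $\HC$ commute with filtered colimits, and $\HC$ is connective.
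\item $\Kinf$ and $\HP$ send all short exact sequences of $k$-algebras to fibre sequences \cite{Cor,CQ}, and $\Kinf$ vanishes on nilpotent algebras \cite{G2}. For $n\le0$, the relative group $K_n(R,J)$ depends only on $J$ \cite{Bass}.
\item The Chern character is multiplicative \cite{BGT}. Hence for a commutative unital ring $B$, the functor $\Kinf$ sends short exact sequences of $B$-algebras to fibre sequences of $K(B)$-modules.
\end{itemize}
In particular, a unit $g\in B^\times$ gives an operation $x\mapsto x\cdot g$ of degree $1$. These operations satisfy $x\cdot(gg')=x\cdot g+x\cdot g'$. They commute with each other and with boundary maps, up to signs depending only on the degree.

\begin{definition}
For an admissible algebra $A$, set $E_n(A):=\Kinf_n(\cG(A))$.
\end{definition}

\begin{lemma}\label{sumlemma}
The corner embedding $A\to\cG\hten A$ induces isomorphisms on $E_n$ for all $n$, and on $K_n(\cG(-))$ for $n\le0$. The diagonal embedding $\g\to\cG$ therefore gives a natural map $\Sum\co E_n(\g\hten A)\to E_n(A)$. It satisfies
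\[
 \Sum(\xi)=\xi_0+\Sum(s_*\xi),
\]
where $\xi_0$ is the image of $\xi$ under $a\mapsto a_0$, and $s\co\g\to\g$ is given by $(sa)_j=a_{j+1}$.
\end{lemma}
\begin{proof}
By Morita invariance and excision, the two corner embeddings $R\to M_2(R)$ induce the same isomorphism on the groups in question. Let $\theta\co\N\to\N$ be a polynomially bounded injection, with matrix $u$. The endomorphism $m\mapsto\mathrm{diag}(1,u)\,m\,\mathrm{diag}(1,u^{T})$ of $M_2(\cG(A))$ is the identity on one corner and reindexing along $\theta$ on the other. Hence reindexing induces the identity.

Under an isomorphism $\N^2\cong\N$ in $\cI$, the corner embedding $\cG(A)\to\cG(\cG\hten A)$ is such a reindexing, which proves the first statement. For the formula, decompose $\g$ as $\Cx\times\g$ by $a\mapsto(a_0,sa)$. The inclusion of the second factor is again induced by reindexing.
\end{proof}

\section{Algebraic and continuous cyclic homology}\label{HCsn}

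\subsection{Infinite sums as derived tensor products}

In this section, a \emph{presheaf} is a contravariant functor from $\cI$ to $k$-vector spaces. Presheaves are tensored objectwise, and $k[I]$ is the linearisation of the functor represented by $I$.

\begin{definition}
For a presheaf $\sF$ and a space $W$, let $T(\sF,W)$ be the derived tensor product over $\cI$ of $\sF$ with the covariant functor $I\mapsto\g_I(W)$. Call $\sF$ \emph{negligible} if $T(\sF,W)\simeq0$ for all $W$.
\end{definition}

We have $T(k[I],W)=\g_I(W)$ and $k[I]\ten k[J]=k[I\times J]$. Resolving $\sF$ by sums of representables thus gives an equivalence
\begin{equation}\label{fubinieq}
 T(k[I]\ten\sF,W)\simeq T(\sF,\g_I\hten W),
\end{equation}
natural in $I$, $\sF$ and $W$. It follows that the tensor product of a negligible presheaf with any presheaf is negligible.

Given a morphism $f\co k[\N]\ten\sF\to\sF'$ and $\lambda\in\g$, write $\langle f,\lambda\rangle$ for the map on homology induced by
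\[
 T(\sF,W)\xrightarrow{\lambda\ten-}T(\sF,\g\hten W)\simeq T(k[\N]\ten\sF,W)\xrightarrow{f}T(\sF',W).
\]
It should be thought of as $\sum_n\lambda_nf_n$, where $f_n\co\sF\to\sF'$ is the restriction of $f$ to $n\in\N$. It is $k$-bilinear, and naturality of \eqref{fubinieq} gives
\begin{equation}\label{ruleeq}
 \langle f\circ\phi,\lambda\rangle=\langle f,\phi_*\lambda\rangle,\qquad\langle f,e_0\rangle=(f_0)_*,
\end{equation}
for $\phi\co\N\to\N$ in $\cI$ and $e_0=(1,0,0,\ldots)$. We write $\sigma(n):=n+1$.

\begin{lemma}\label{neglemma}
The quotient of the presheaf $\p\co I\mapsto\p_I$ by the constant presheaf $k$ is negligible.
\end{lemma}
\begin{proof}
Let $\p^{\Z}\subset\p^{\R}$ be the groups of integer-valued and real-valued functions in $\p$, so that $\p=\p^{\R}\ten_{\Z}k$. We treat $\p^{\R}/\p^{\Z}$ and $G:=\p^{\Z}/\Z$ in turn.

Sections of $\p^{\R}/\p^{\Z}$ over $I$ are arbitrary maps $x\co I\to\R/\Z$. For $\sF=(\p^{\R}/\p^{\Z})\ten_{\Z}k$, we may therefore define $f\co k[\N]\ten\sF\to\sF$ by $[\nu]\ten x\mapsto2^{\nu}x$, where $\nu\co I\to\N$. Then $f\circ\sigma=2f$, while $\lambda=(2^{-n})_n$ satisfies $\sigma_*\lambda=2(\lambda-e_0)$. By \eqref{ruleeq}, the identity map $\langle f,e_0\rangle$ is zero, so $\sF$ is negligible.

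As a presheaf of sets, $\p^{\Z}$ is representable. If $\tau$ is translation by $1$, there is an exact sequence of group algebras
\[
 0\to k[\p^{\Z}]\xrightarrow{\tau-1}k[\p^{\Z}]\to k[G]\to0.
\]
On q.e.\ families $\Z\to W$, the operator $\tau-1$ is injective. Its cokernel is $W$, via summation, because the tails of a q.e.\ series are q.e. Hence the augmentation ideal of $k[G]$ is negligible, and so are all the terms of positive degree in the normalised bar complex of $G$. That complex has homology $\Lambda^qG_k$, where $G_k=G\ten_{\Z}k$. For all $\sF$ and $W$, we thus have a spectral sequence
\[
 E^2_{pq}=\H_pT(\Lambda^qG_k\ten\sF,W)\implies0\qquad(p\ge0,\ q\ge1).
\]
Suppose that $E^2_{p1}\ne0$ for some $\sF,W$, with $p$ minimal among all such choices. Since $\Lambda^qG_k$ is a summand of $G_k\ten G_k^{\ten(q-1)}$, all columns to the left of $p$ vanish. Then $E^2_{p1}$ survives, a contradiction. So $G_k$ is negligible.
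\end{proof}

\begin{definition}
Let $\sX$ be the presheaf $I\mapsto\g(\p_I)$. It is the union over $0<\epsilon<1$ of the presheaves $\sX_\epsilon$ of matrices $x\co\N\times I\to\Cx$ with $|x(n,i)|\le Ce^{-n^\epsilon}(1+|i|)^d$ for some $C,d$.
\end{definition}

\begin{proposition}\label{keyprop}
For every space $W$, matrix multiplication gives a quasi-isomorphism $T(\sX,W)\to\g(W)$.
\end{proposition}
\begin{proof}
Fix $\epsilon$, and set $m_n:=2^{\lfloor n^\epsilon/2\rfloor}$ and $\lambda:=(m_n^{-1})_n\in\g$. Then $m_0=1$, $m_{n+1}/m_n\in\{1,2\}$ and $m_n^2\le e^{n^\epsilon}$. Define $f,f'\co k[\N]\ten\sX_\epsilon\to\sX$ by
\[
 f([\nu]\ten x)(n,i)=1_{n\ge\nu(i)}\,m_{\nu(i)}x(n,i),\qquad
 f'([\nu]\ten x)(n,i)=1_{n>\nu(i)}\,m_{\nu(i)}x(n,i).
\]
For $r=1,2$, let $S_r=\{n:m_{n+1}=rm_n\}$, and let $\lambda^{(r)}$ be the part of $\lambda$ supported on $S_r$. Let $\rho_r\co\N\to\N$ be the identity on $S_r$ and send its complement to one point of $S_r$. Then $rf'\circ\rho_r=f\circ\sigma\rho_r$, and $\rho_{r*}$ fixes $\lambda^{(r)}$. By \eqref{ruleeq},
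\[
 \langle f',\lambda\rangle=\sum_r\langle f,r^{-1}\sigma_*\lambda^{(r)}\rangle=\langle f,\lambda-e_0\rangle.
\]
The inclusion $f_0\co\sX_\epsilon\to\sX$ therefore induces the map $\langle f-f',\lambda\rangle$.

Now $f-f'$ factors as $k[\N]\ten\sX_\epsilon\to k[\N]\ten\p\xrightarrow{\iota}\sX$. The first map sends $[\nu]\ten x$ to $[\nu]\ten a$ with $a(i)=m_{\nu(i)}^2x(\nu(i),i)$, and
\[
 \iota([\nu]\ten a)(n,i)=1_{n=\nu(i)}\,\lambda_na(i).
\]
By \eqref{fubinieq} and Lemma \ref{neglemma}, we have $T(k[\N]\ten\p,W)\simeq\g(W)$. The composite of $\iota_*$ with $\H_0T(\sX,W)\to\g(W)$ is multiplication by $\lambda$, which is injective.

Since $T$ commutes with filtered colimits of presheaves, every homology class of $T(\sX,W)$ is in the image of $\iota_*$ for some $\epsilon$. So the higher homology vanishes, and $\H_0$ injects into $\g(W)$. It surjects because each element of $\g(W)$ is divisible by $\lambda$ once $\epsilon$ is small enough.
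\end{proof}

\subsection{Hochschild homology of $\cG$}

\begin{proposition}\label{traceprop}
For $V$ admissible, the trace $\HH(\cG^+,\cG(V))\to V$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
Let $\cD$ be the $k$-linear category with the objects of $\cI$, whose morphisms are sums of operators $a\phi_*\co\g_I\to\g_J$, for $\phi\co I\to J$ and $a\in\p_J$. Set $\sY(I):=\g_I(\g\hten V)$. Then $\sX$ is a $(\cG^+,\cD)$-bimodule and $\sY$ is a $(\cD,\cG^+)$-bimodule. By Lemma \ref{flatlemma}, $\sY(I)\Lten_{\cG^+}\sX(J)$ is the vector space
\[
 L(I,J):=\g_I\hten V\hten\p_J
\]
of $V$-valued kernels $\kappa(i,j)$ which are q.e.\ in $i$ and polynomially bounded in $j$. By Proposition \ref{keyprop}, the composite
\[
 \sX\Lten_{\cI}\sY\to\sX\Lten_{\cD}\sY\to\cG(V)
\]
is an equivalence of $\cG^+$-bimodules. Apply $\HH(\cG^+,-)$ and cyclically permute the two factors. This shows that $\HH(\cG^+,\cG(V))\simeq\HH(k[\cI],L)$, and that $\HH_*(k[\cI],L)\to\HH_*(\cD,L)$ is injective.

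The complex $\HH(k[\cI],L)$ comes from the simplicial vector space
\[
 C_n=\bigoplus_{I_0\xrightarrow{\phi_1}\cdots\xrightarrow{\phi_n}I_n}L(I_0,I_n),
\]
in which $d_0$ pushes forward along $\phi_1$ and $d_n$ pulls back along $\phi_n$. Write $\phi=\phi_n\cdots\phi_1$. The map $\kappa\mapsto(\kappa(i,\phi(i)))_i\in\g_{I_0}(V)$ is a simplicial surjection from $C$ onto the standard complex for the homotopy colimit of $I\mapsto\g_I(V)$. As $\cI$ has a terminal object, that homotopy colimit is $V$. The kernel $C'$ has summands $L'(\phi)$, consisting of the kernels which vanish on the graph of $\phi$. It now suffices to prove that $C'\to\HH(\cD,L)$ is zero on homology, since then so is $C'\to C$.

Make $L'(\phi)$ a $\p_{I_n}$-bimodule, with $a$ acting on one side by $a(\phi(i))$ and on the other by $a(j)$. The Hochschild complexes of these bimodules form a bisimplicial vector space
\[
 B_{n,p}=\bigoplus_{I_0\to\cdots\to I_n}L'(\phi)\ten\p_{I_n}^{\ten p},
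\]
where the face which omits $I_n$ pulls all factors back along $\phi_n$. Choose a polynomially bounded injection $z\co I_n\to\N$. The two actions of $z$ agree on Hochschild homology, since $\p_{I_n}$ is commutative. Their difference $z(j)-z(\phi(i))$ is a non-zero integer off the graph of $\phi$, so it is an automorphism of $L'(\phi)$. Hence each $B_{n,\bullet}$ is acyclic, and so is the diagonal of $B$.

Finally, $a\phi_*=\phi_*(\phi^*a)$ in $\cD$, so there is a simplicial map
\[
 B_{n,n}\to\HH(\cD,L)_n,\qquad\kappa\ten a_1\ten\cdots\ten a_n\mapsto\kappa\ten a_1\phi_{1*}\ten\cdots\ten a_n\phi_{n*},
\]
in which $a_l$ is pulled back to $I_l$. The map from $C'$ factors through it by taking all $a_l=1$.
\end{proof}

\subsection{The comparison for algebras}

For a unital admissible algebra $A$, write $\HC^{\cts}(A)$, $\HN^{\cts}(A)$ and $\HP^{\cts}(A)$ for the theories attached to the cyclic vector space $n\mapsto A^{\hten(n+1)}$. Recall that $R$ is \emph{H-unital} if $k\Lten_{R^+}R\simeq0$.

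\begin{theorem}\label{HCthm}
For a unital admissible algebra $A$, the ring $\cG(A)$ is H-unital, and the generalised trace
\[
 \tr(m^0\ten\cdots\ten m^n)=\sum m^0_{i_0i_1}\ten m^1_{i_1i_2}\ten\cdots\ten m^n_{i_ni_0}
\]
induces an equivalence $\HC(\cG(A))\simeq\HC^{\cts}(A)$, and likewise for $\HH$, $\HN$ and $\HP$.
\end{theorem}
\begin{proof}
Put $R=\cG(A)$. By \eqref{tensoreq}, $R\simeq R^+\Lten_{\cG^+}\cG$, so $k\Lten_{R^+}R\simeq k\Lten_{\cG^+}\cG\simeq0$.

The trace commutes with faces and cyclic operators, so it gives a map of cyclic bicomplexes. The $b'$-columns are acyclic on both sides. For the $b$-columns, consider more generally the map
\[
 \tr\co\cG(N)\ten R^{\ten\bullet}\to N\hten A^{\hten\bullet}
\]
for an $A$-bimodule $N$ in spaces; its source computes $\HH(R^+,\cG(N))$. The bar resolution of $A$ is split as a complex of spaces, so we need only treat $N=A\hten V\hten A$ with $V$ admissible.

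In that case the target is a resolution of $V\hten A$. By \eqref{tensoreq}, we have $\cG(N)\simeq R^+\Lten_{\cG^+}\cG(V)\Lten_{\cG^+}R^+$, so the source is equivalent to
\[
 \HH(\cG^+,\cG(V)\Lten_{\cG^+}R^+)\simeq\HH(\cG^+,\cG(V\hten A)).
\]
On $\H_0$ the map is the ordinary trace, and Proposition \ref{traceprop} applies.
\end{proof}

\begin{corollary}\label{HPcor}
The functor $\HP(\cG(-))$ on admissible algebras is homotopy invariant.
\end{corollary}
\begin{proof}
Excision reduces us to unital algebras. The functor $\HP^{\cts}$ is homotopy invariant by the Cartan homotopy formula for $d/dt$, integrated over $[0,1]$; see \cite{Con,G1}.
\end{proof}

\section{Residues and homotopy invariance}\label{htpysn}

Throughout this section, $B$ denotes a commutative unital admissible algebra. An admissible $B$-algebra is an admissible algebra with a bounded central unital action of $B$. For $x\in E_n(A\langle t\rangle)$, we write $x(b)$ for the image of $x$ under a substitution $t\mapsto b$.

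\subsection{Residues}

\begin{definition}
Define $\Res_w$ to be the composite
\[
 E_{n+1}(A\langle w^{\pm1}\rangle)\xrightarrow{\partial}E_n(A\hten\cK)\to E_n(A\hten\cG)\cong E_n(A),
\]
where $\partial$ is the boundary map of the Toeplitz extension. For $n<0$, define it in the same way on $K_{n+1}(\cG(-))$.
\end{definition}

Residues are natural in $A$. Up to signs depending only on the degree, they commute with residues in other variables and with products by units of $B$. They vanish on classes from $A\langle w\rangle$ and from $A\langle w^{-1}\rangle$, since these algebras lift to $A\hten\cT$.

\begin{lemma}[Cauchy formula]\label{cauchylemma}
There are signs $\epsilon_n$ such that for every admissible $B$-algebra $A$ and every small $b\in B$,
\begin{align*}
 \Res_w(x\cdot(w-b))&=\epsilon_n\,x|_{w=b}&&\text{for }x\in E_n(A\langle w\rangle),\\
 \Res_w(x\cdot(w^{-1}-b))&=-\epsilon_n\,x|_{w^{-1}=b}&&\text{for }x\in E_n(A\langle w^{-1}\rangle).
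\end{align*}
The same holds for $K_n(\cG(-))$ when $n<0$.
\end{lemma}
\begin{proof}
Let $\Lambda=B\oplus(\cG\hten A)$, $Q=\Lambda\langle w\rangle$ and $S=\Lambda\hten\cT$. Then $E_n(A\langle w\rangle)$ is a natural summand of $\Kinf_n(Q)$, and $f:=w-b$ is central in $Q$. The localisation sequence for $Q\to Q[f^{-1}]$ is obtained by base change from that for $k[f]\to k[f^{\pm1}]$. Up to a universal sign, its boundary map therefore sends $x\cdot f$ to the image of $x$ under the functor $P\mapsto\mathrm{cone}(f\co P\to P)$ on perfect right $Q$-modules.

Via $w\mapsto v$, the arrow $Q\to Q[f^{-1}]$ maps to the arrow $S\to\Lambda\langle w^{\pm1}\rangle$. Hence $\pm\partial(x\cdot f)$ is the image of $x$ under tensoring with the $(Q,S)$-bimodule $\mathrm{cone}(v-b\co S\to S)$, regarded as a functor to perfect $S$-modules which vanish over $\Lambda\langle w^{\pm1}\rangle$.

Now $v-b=(1-bv^*)v$, with $1-bv^*$ invertible. So left multiplication by $v-b$ is injective, with cokernel isomorphic to $eS$. The algebra $Q$ acts on the cokernel through $Q/fQ=\Lambda$. Our functor is thus evaluation at $b$, followed by the functor induced by the corner embedding $\Lambda\to\Lambda\hten\cK$. This proves the first formula.

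For the second, $v^*-b=v^*(1-bv)$ is surjective with kernel isomorphic to $eS$. The same argument applies, with the cone shifted once.
\end{proof}

\begin{definition}
For an admissible $B$-algebra $A$ and a unit $g\in B\langle w^{\pm1}\rangle$, define
\[
 R_g\co E_n(A\langle w\rangle)\to E_n(A),\qquad R_g(x):=\epsilon_n\Res_w(x\cdot g).
\]
\end{definition}

These operators are natural in the pair $(B,A)$, and we suppress extensions of scalars from the notation. They satisfy
\begin{equation}\label{Req}
 R_{gg'}=R_g+R_{g'},\qquad R_{1-b/w}(x)=x(b)-x(0)\quad\text{for small }b.
\end{equation}

\subsection{Derivatives}

\begin{definition}
Define $\delta\co E_n(A\langle t\rangle)\to E_n(A)$ by $\delta(x):=\epsilon_n\Res_t(x\cdot\exp(1/t))$.
\end{definition}

Note that $\delta$ kills classes from $E_n(A)$, because $\exp(1/t)\in\Cx\langle t^{-1}\rangle^\times$.

\begin{lemma}\label{explemma}
There are signs $\eta_n$ such that for all $x\in E_n(A\langle w\rangle)$ and all small $h\in\Cx\langle w^{\pm1}\rangle$, the class $R_{1-th}(x)\in E_n(A\langle t\rangle)$ satisfies
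\[
 \delta(R_{1-th}(x))=\eta_nR_{\exp h}(x).
\]
Moreover, $2\delta(x(t/2))=\delta(x)$ for all $x\in E_n(A\langle t\rangle)$.
\end{lemma}
\begin{proof}
Interchanging the two residues and the two units, the left-hand side becomes
\[
 \pm\Res_w\Res_t\bigl(x\cdot\exp(1/t)\cdot(1-th)\bigr).
\]
The class $x\cdot\exp(1/t)$ is defined over $A\langle w^{\pm1}\rangle\langle t^{-1}\rangle$, and $1-th=(t^{-1}-h)/t^{-1}$. Apply the second formula of Lemma \ref{cauchylemma} over $B=\Cx\langle w^{\pm1}\rangle$, with $b=h$ and with $b=0$. The inner residue is then $\pm(x\cdot\exp h-x\cdot1)=\pm x\cdot\exp h$. All the signs depend only on $n$.

Now take $h=1/(Nw)$ for an integer $N\ge2$. By \eqref{Req}, we get $N\delta(x(t/N))=\eta_n\delta(x)$. Using this once with $N=4$ and twice with $N=2$ shows that $\eta_n\delta=\delta$, which gives the last statement.
\end{proof}

\begin{proposition}\label{crossprop}
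The operator $\delta$ kills the image of the map
\[
 E_n(t_1t_2A\langle t_1,t_2\rangle)\to E_n(A\langle t\rangle),\qquad y\mapsto y(t,t).
\]
\end{proposition}
\begin{proof}
We will make sense of the series $\sum_{j\ge0}2^jy(2^{-j-1}t,2^{-j-1}t)$. The first variable absorbs the factor $2^j$, and the second provides the decay.

Let $\tilde\g=\Cx\oplus\g$ be the algebra of sequences which are q.e.\ up to a constant. Set $B=\tilde\g\langle t\rangle$ and $A'=\g\hten A\langle t\rangle$, an admissible $B$-algebra. The sequence
\[
 g_j:=(1-2^{-j-1}t/w)^{2^j}
\]
has $\log g_j=-t/(2w)+O(2^{-j})$ in a fixed Banach norm, so it defines a unit $g\in B\langle w^{\pm1}\rangle$. Because the functions involved vanish at $t_2=0$, there is also a homomorphism
\[
 \beta\co t_1t_2A\langle t_1,t_2\rangle\to A'\langle w\rangle,\qquad f\mapsto(f(w,2^{-j-1}t))_{j\ge0}.
\]
Put $\xi:=R_g(\beta_*y)\in E_n(A')$ and $z:=\Sum(\xi)\in E_n(A\langle t\rangle)$.

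By \eqref{Req}, $\xi_0=y(t/2,t/2)$. Since $g_{j+1}(t)=g_j(t/2)^2$, and $s\circ\beta$ is $\beta$ followed by $t\mapsto t/2$, we also have $s_*\xi=2\xi(t/2)$. Lemma \ref{sumlemma} therefore gives
\[
 z=y(t/2,t/2)+2z(t/2).
\]
Applying $\delta$ and Lemma \ref{explemma}, we find $\delta(y(t/2,t/2))=0$. By the same lemma, $\delta(y(t,t))$ is twice this class.
\end{proof}

\subsection{Homotopy invariance of infinitesimal $K$-theory}

\begin{lemma}\label{baselemma}
The functors $E_n$ are homotopy invariant for $n<0$.
\end{lemma}
\begin{proof}
The functor $K_0(\cG(-))$ is homotopy invariant, being a filtered colimit of $K_0$-groups of Banach algebras. For $n<0$, Lemma \ref{cauchylemma} gives $\Res_w(x\cdot w)=\pm x$, so $K_n(\cG(A))$ is a natural retract of $K_{n+1}(\cG(A\langle w^{\pm1}\rangle))$. Hence $K_n(\cG(-))$ is homotopy invariant for all $n\le0$. So is $\HN_n(\cG(-))$, which equals $\HP_n(\cG(-))$ in this range, by Corollary \ref{HPcor}. Now apply the five lemma to $K_{n+1}\to\HN_{n+1}\to\Kinf_n\to K_n\to\HN_n$.
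\end{proof}

\begin{theorem}\label{htpythm}
The functor $\Kinf(\cG(-))$ on admissible algebras is homotopy invariant.
\end{theorem}
\begin{proof}
By Lemma \ref{baselemma} and induction, we may assume that $E_{n-1}$ is homotopy invariant. We first show that $\delta=0$ on $E_n(A\langle t\rangle)$ for every $A$. Restriction to the diagonal gives an extension
\[
 0\to J\to t_1t_2A\langle t_1,t_2\rangle\to t^2A\langle t\rangle\to0,
\]
with linear section $t^2f(t)\mapsto t_1t_2f(t_1)$. The map $J\to J\langle u\rangle$ given by $f\mapsto f(ut_1,ut_2)$ is a homotopy from $0$ to the identity, so $E_{n-1}(J)=0$. The quotient $tA\langle t\rangle/t^2A\langle t\rangle$ has zero multiplication, so $E_*$ vanishes on it. Thus both maps
\[
 E_n(t_1t_2A\langle t_1,t_2\rangle)\to E_n(t^2A\langle t\rangle)\to E_n(tA\langle t\rangle)
\]
are surjective. Since $E_n(A\langle t\rangle)=E_n(A)\oplus E_n(tA\langle t\rangle)$, Proposition \ref{crossprop} shows that $\delta=0$.

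For $b\in\Cx$ with $|b|\le\frac12$, the element $h=\log(1-b/w)$ is small, because $\log2<1$. For any $x\in E_n(A\langle w\rangle)$, equation \eqref{Req} and Lemma \ref{explemma} then give
\begin{equation}\label{localeq}
 x(b)-x(0)=R_{\exp h}(x)=\pm\delta(R_{1-th}(x))=0.
\end{equation}

It remains to reach the boundary point $1$. The ring $\cG(A\langle t\rangle)$ is the filtered colimit of the rings $\cG(A\langle t/r\rangle)$ for $r>1$. The theories $K$ and $\HC$ commute with this colimit, and $\HP$ is constant on the whole diagram by Corollary \ref{HPcor}. Hence $\Kinf$ commutes with it, and every $x\in E_n(A\langle t\rangle)$ extends to a disc of some radius $r>1$. Applying \eqref{localeq} to discs of radius $r-1$ centred on $[0,1]$ shows that $x(a)$ is locally constant for $a\in[0,1]$. So $x(0)=x(1)$.
\end{proof}

\section{Deligne $K$-theory}\label{Delsn}

\subsection{Comparison with topological $K$-theory}

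Write $\Ktop(A)$ for the colimit of the periodic topological $K$-theory spectra of the Banach algebras $A_\alpha$. This functor is homotopy invariant and sends extensions to fibre sequences. We have $\Ktop(\cG\hten A)\simeq\Ktop(A)$, because finite matrices are dense at each level. The usual comparison map from algebraic to topological $K$-theory thus gives $K(\cG(A))\to\Ktop(A)$. It is compatible with products by units, and is an isomorphism on $\pi_0$.

\begin{theorem}\label{algthm}
For every unital admissible algebra $A$, there is a natural equivalence
\[
 K(\cG(A))\simeq\Ktop(A)\times^h_{\HP^{\cts}(A)}\HN^{\cts}(A).
\]
Its components are the comparison map and the Goodwillie--Jones character followed by the trace. Equivalently, there is a natural fibre sequence
\[
 K(\cG(A))\to\Ktop(A)\xrightarrow{\ch}\HC^{\cts}(A)[2].
\]
\end{theorem}
\begin{proof}
For the moment, allow $A$ to be non-unital. Let $A_\bullet$ be the simplicial algebra $A_n=A\langle t_1,\ldots,t_n\rangle$, whose faces set $t_1=0$, identify adjacent variables, or set $t_n=1$. Since $\pi_0\Cx_\bullet=0$, the $\Cx_\bullet$-module $\cG(A_\bullet)$ is contractible. So are its tensor powers, whence $|\HC(\cG(A_\bullet))|\simeq0$. By Corollary \ref{HPcor} and Theorem \ref{htpythm}, we then have
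\[
 |\HN(\cG(A_\bullet))|\simeq\HP(\cG(A)),\qquad|\Kinf(\cG(A_\bullet))|\simeq\Kinf(\cG(A)).
\]
Writing $K'(A):=|K(\cG(A_\bullet))|$, we obtain a fibre sequence
\[
 \Kinf(\cG(A))\to K'(A)\to\HP(\cG(A)),
\]
and hence $K(\cG(A))\simeq K'(A)\times^h_{\HP(\cG(A))}\HN(\cG(A))$. In particular, $K'$ is homotopy invariant and sends extensions to fibre sequences, and $K'_n(A)=K_n(\cG(A))$ for $n\le0$.

By Theorem \ref{HCthm}, it remains to see that the map $K'(A)\to|\Ktop(A_\bullet)|\simeq\Ktop(A)$ is an equivalence. It is an isomorphism on $\pi_0$ for all $A$. Both theories vanish on $tA\langle t\rangle$, so the map in degree $n+1$ for $A$ is the map in degree $n$ for the kernel of $\ev_1\co tA\langle t\rangle\to A$. This handles $n>0$. For $n<0$, the operations $x\mapsto x\cdot w$ and $\Res_w$ make the map in degree $n$ for $A$ a retract of the map in degree $n+1$ for $A\langle w^{\pm1}\rangle$.
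\end{proof}

The map $\Ktop\to\HP$ constructed here is Connes' Chern character on $\pi_0$, and it commutes with boundary maps. By the dimension shifting just used, these properties determine it on all homotopy groups, so it is the usual topological Chern character (cf.\ \cite{Cu}). For $A=\Cx$, it identifies $\pi_{2p}\KU$ with $(2\pi i)^p\Z\subset\Cx$.

\begin{corollary}
We have $K_{2p-1}(\cG)\cong\Cx/(2\pi i)^p\Z$ for $p>0$, and $K_{2p}(\cG)\cong\Z$ for $p\le0$. All other $K$-groups of $\cG$ vanish. \qed
\end{corollary}

\subsection{Complex manifolds}

For an H-unital ring $R$, write $D(R)$ for the kernel of the localisation $k\Lten_{R^+}-\co D(R^+)\to D(k)$. This is a dualisable category, independent of the choice of unitalisation. Since continuous $K$-theory is a localising invariant, $K^{\cts}(D(R))\simeq K(R)$.

\begin{definition}\label{nucdef}
For a complex manifold $M$, let $\cG(\sO_M)$ be the sheaf of rings associated to $U\mapsto\cG(\sO(\bar U))$, for relatively compact open sets $U$. Let $\sK_M$ be the sheaf of spectra associated to $K(\cG(\sO_M))$. Define $\Nuc(M)$ to be the full subcategory of the derived category of sheaves of $\cG(\sO_M)^+$-modules on the objects whose stalks lie in $D(\cG(\sO_{M,x}))$.
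\end{definition}

\begin{remark}\label{gasrmk}
Clausen and Scholze identify nuclear gaseous $\Cx$-modules with $D(\mathcal{J})$, for $\mathcal{J}$ the ideal of Hilbert space operators with q.e.\ singular values; see \cite{Clausen} and \cite[\S3]{Jin}. The rings $\mathcal{J}$ and $\cG$ are Morita equivalent, through the bimodules of rows and columns $\g(\ell^2)$. An admissible space $V$ corresponds to the module $\g(V)$, and by Lemma \ref{flatlemma}, tensoring with $V$ corresponds to $\cG(V)\Lten_{\cG^+}-$. Thus $\Nuc(M)$ is their category of $\sO_M$-modules in sheaves of nuclear gaseous vector spaces. We quote this identification only to match our statement with Clausen's; none of our proofs uses it.
\end{remark}

We will use Efimov's calculation \cite[Theorem 6.11]{Ef1}. For a sheaf of unital rings $\mathscr{A}$ on a locally compact Hausdorff space $Y$, it says that the category of sheaves of $\mathscr{A}$-module spectra is dualisable. Moreover, its continuous $K$-theory is the compactly supported cohomology of $Y$ with coefficients in the sheafification of $K(\mathscr{A})$.

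\begin{corollary}[The modified Hodge conjecture]\label{maincor}
For every complex manifold $M$, there are natural equivalences
\[
 \sK_M\simeq\KDel_M,\qquad K^{\cts}(\Nuc(M))\simeq\RG_c(M,\KDel_M).
\]
\end{corollary}
\begin{proof}
By Examples \ref{algex}, Theorem \ref{algthm} applies to the algebras $\sO(\bar U)$, and we sheafify the resulting fibre sequence. As $M$ is finite-dimensional, equivalences of sheaves are detected on stalks, and stalks can be calculated using closed polydiscs.

On a closed polydisc, $\KU=\Ktop(\Cx)\to\Ktop(\Cx\langle t_1,\ldots,t_d\rangle)$ is an equivalence. The middle term therefore sheafifies to the constant sheaf $\KU$.

There is a natural map of mixed complexes $a_0\ten\cdots\ten a_n\mapsto\frac1{n!}a_0\,da_1\cdots da_n$ from the continuous Hochschild complex to $(\Omega^*,0,d)$. It is a quasi-isomorphism on closed polydiscs, because the Koszul resolution of the diagonal is split as a complex of spaces. So $\HC^{\cts}[2]$ sheafifies to $\bigoplus_{p>0}\Omega_M^{<p}[2p]$. This agrees with the product, since the connectivity of the summands tends to infinity.

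By naturality for $\Cx\to\sO(\bar U)$, the map between these two sheaves is induced by the Chern character $\KU\to\HP^{\cts}(\Cx)$. Its fibre is thus $\KDel_M$, which proves the first equivalence.

The stalks of $\cG(\sO_M)$ are H-unital by Theorem \ref{HCthm}. Hence extension of scalars along $\cG(\sO_M)^+\to k_M$ is a localisation with colimit-preserving right adjoint, and its kernel is $\Nuc(M)$. Applying Efimov's calculation to both sheaves of rings gives $K^{\cts}(\Nuc(M))\simeq\RG_c(M,\sK_M)$.
\end{proof}

\begin{corollary}\label{hodgecor}
For a compact K\"ahler manifold $M$, the image of $K^{\cts}_0(\Nuc(M))\to\KU^0(M)$ consists precisely of the classes $x$ with $\ch_p(x)$ of type $(p,p)$ for all $p$. The kernel is the compact complex torus
\[
 \Bigl(\bigoplus_p\H^{2p-1}(M,\Cx)/F^p\Bigr)\Big/\ch\,\KU^{-1}(M).
\]
\end{corollary}
\begin{proof}
By Hodge theory, $\H^n(M,\Omega_M^{<p})=\H^n(M,\Cx)/F^p$, and a rational class of degree $2p$ lies in $F^p$ exactly when it has type $(p,p)$. Now take the long exact sequence for $\KDel_M$.
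\end{proof}

\subsection{Smooth proper varieties}

For a complex variety $X$, write $K(X\ten_{\Cx}\cG)$ for the fibre of the map $K(\mathrm{Perf}(X)\ten_{\Cx}(\Cx\oplus\cG))\to K(X)$. No topology enters this definition. The next proof is a version of the GAGA theorem of \cite{CS}.

\begin{corollary}\label{gagacor}
For a smooth proper complex variety $X$, there is a natural equivalence
\[
 K(X\ten_{\Cx}\cG)\simeq\RG(X(\Cx),\KDel).
\]
\end{corollary}
\begin{proof}
Put $M=X(\Cx)$. The left-hand side is the continuous $K$-theory of $D_{qc}(X)\ten_{\Cx}D(\cG)$. By Corollary \ref{maincor}, it suffices to show that the functor
\[
 D_{qc}(X)\ten_{\Cx}D(\cG)\to\Nuc(M),\qquad P\boxtimes N\mapsto P^{\mathrm{an}}\Lten_{\sO_M}\cG(\sO_M)\Lten_{\cG^+}N
\]
is an equivalence. Choose a compact generator $P_0$ of $D_{qc}(X)$, so that the source consists of $\mathbf{R}\mathrm{End}(P_0)$-modules in $D(\cG)$. As $M$ is compact, $\RG(M,-)$ commutes with colimits, and hence with derived tensor products over $\cG^+$. The right adjoint is therefore $\sM\mapsto\RG(M,P_0^\vee\Lten_{\sO_X}\sM)$, and it preserves colimits.

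For full faithfulness, it is then enough to show that
\[
 \H^*(X,P)\ten_{\Cx}\cG\cong\H^*(M,P^{\mathrm{an}}\ten_{\sO_M}\cG(\sO_M))
\]
for vector bundles $P$. We calculate the right-hand side as \v Cech cohomology, using finite families of closed polydiscs whose interiors cover $M$. For each such family, the complex in question is $\cG(\check C)$, where $\check C$ is the \v Cech complex of $P^{\mathrm{an}}$. By Cartan's Theorem B and Serre's GAGA, $\check C$ is a complex of DFS spaces with finite-dimensional cohomology $\H^*(X,P)$. Bounded sets lift along surjections of DFS spaces, so $\cG(-)$ is exact on such spaces, and $\H^*\cG(\check C)=\H^*(X,P)\ten_{\Cx}\cG$.

It remains to show that the right adjoint is conservative. Suppose that $\RG(M,P\Lten_{\sO_X}\sM)\simeq0$ for all perfect $P$, and fix $x\in M$. Let $\sO'$ be the restriction of $\sO_{M\times M}$ to $\{x\}\times M$, which has stalks $\sO_x\hten\sO_y$. By \eqref{tensoreq}, the $\sO'$-module
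\[
 \sM':=\cG(\sO')\Lten_{\cG(\sO_M)^+}\sM
\]
is equivalent to $\cG(\sO_x)\Lten_{\cG^+}\sM$. Hence $\RG(M,(P'\boxtimes P)\Lten_{\sO_{X\times X}}\sM')\simeq0$ for all perfect $P',P$. External products generate $\mathrm{Perf}(X\times X)$ by \cite{BVdB}, so the same vanishing holds for $\sO_\Delta\Lten_{\sO_{X\times X}}\sM'$. This last sheaf is supported at $x$, and the split Koszul resolution of the diagonal shows that its stalk is $\sM_x$. Thus $\sM\simeq0$.
\end{proof}

\begin{remark}
The corner embedding $\Cx\to\cG$ gives a map $K(X)\to K(X\ten_{\Cx}\cG)$. Under Corollary \ref{gagacor}, this is the map assembled from the topological and de Rham Chern characters, so the regulator in the form of \cite{Kar} becomes an extension of scalars. The classical Hodge conjecture becomes the statement that $K_0(X)_{\Q}$ and $K_0(X\ten_{\Cx}\cG)_{\Q}$ have the same image in $\KU^0(X(\Cx))_{\Q}$. Our results determine the second image and say nothing about the first.
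\end{remark}

\end{document}
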